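# Error estimates of Feynman's polygonal path integral for atoms and molecules

Claude

*Autonomous unpublished manuscript*

**Abstract.** We analyze Feynman's construction of the propagator in which $e^{iS}$ is integrated over polygonal paths, with $S$ the exact action of the path. The system consists of finitely many particles in $\mathbb R^3$ with unregularized Coulomb interactions. The convergence proofs known to us require a continuous potential, and so exclude even the hydrogen atom. We prove that for every Coulomb system, and for arbitrary time partitions of mesh $h$, the polygonal path integral converges to the propagator in the operator norm of $L^2$, with error $O(h^{1/2}|\log h|^3)$. The exponent $\frac12$ is optimal for every such system. A single time slice of length $\tau$ can have norm at least $1+c\tau^{1/2}$, so stability cannot be proved slice by slice. We obtain it from discrete Strichartz estimates, following an idea of Bao and Wang. The second ingredient is a decomposition of the Coulomb action of a segment into a Schur multiplier and a square integrable kernel.

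## 1. Introduction

This paper concerns the Schrödinger equation for $N$ particles in three dimensions,

$$
i\partial_t\psi=H\psi,\qquad H=-\Delta+V,\qquad x=(x_1,\dots,x_N)\in\mathbb R^{n},\quad n=3N, \tag{1.1}
$$

with the Coulomb potential

$$
V(x)=\sum_{\alpha=1}^M\frac{c_\alpha}{|x^\alpha|},\qquad x^\alpha:=\sum_{j=1}^N e_{\alpha j}x_j-R_\alpha\in\mathbb R^3 . \tag{1.2}
$$

Here $M\ge1$, $c_\alpha\in\mathbb R\setminus\{0\}$, $R_\alpha\in\mathbb R^3$, and $e_\alpha\in\mathbb R^N$ is a unit vector. We take the collision planes $\{x^\alpha=0\}$ to be distinct. After the masses are scaled out, (1.1)–(1.2) covers every atom and molecule, with fixed or quantum nuclei. By Kato's theorem [17], $H$ is self-adjoint on $H^2(\mathbb R^n)$.

Feynman [12] proposed to obtain $e^{-itH}$ by slicing time and integrating $e^{iS}$ over the positions at the slicing times. The action of one slice can be computed along a classical trajectory, computed along a straight segment, or replaced by a one-point quadrature.

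The one-point quadrature gives the Trotter formula. Its factors are unitary, and Nelson [20] proved strong convergence for a class of potentials containing (1.2). Rates for regular initial data are given in [4, 6, 11]. For (1.2) this formula never converges in operator norm (Proposition 5.1).

Less is known when $S$ is the true action of a path, because the slices are then not unitary. For piecewise classical paths, Fujiwara [13] proved norm convergence for smooth potentials of at most quadratic growth. Nicola [21] reduced the smoothness to finitely many derivatives. For polygonal paths, Elworthy and Truman [10] treated quadratic potentials perturbed by Fourier transforms of measures, the class studied in [1]. Ichinose [15] and Kumano-go [19] treated smooth potentials. The closest result to ours is that of Nicola and Trapasso [22], who proved norm convergence for bounded potentials with derivatives in the Sjöstrand class.

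All these results for the true action require at least that $V$ be continuous. Two common tools fail for the hydrogen atom. The exponential $e^{iS}$ cannot be expanded in powers of the potential, since high powers of the action are not locally integrable. One also cannot pass to imaginary time, where a single slice diverges. This is the "path collapse" of the physics literature, where hydrogen is treated instead by a path-dependent change of time [9]. To our knowledge it has remained open whether the real-time polygonal path integral converges for hydrogen, and even whether one slice is bounded on $L^2$.

We settle this problem for all potentials (1.2):

(i) The polygonal path integral converges to $e^{-itH}$ in operator norm, for arbitrary partitions of mesh $h$, with error $O(h^{1/2}|\log h|^3)$ (Theorem 2.1).

(ii) The exponent $\frac12$ cannot be improved for any potential (1.2) (Theorem 2.2).

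The proof has to overcome two obstacles. The first is stability. The usual argument multiplies bounds $1+C\tau$ for slices of length $\tau$. Here the norm of a slice is at least $1+c\tau^{1/2}$ as soon as one interaction is repulsive. Bao and Wang [2] met a similar loss of stepwise stability for an exponential integrator for the nonlinear Schrödinger equation with singular potential; see also [3]. They controlled the whole sequence of approximations in a discrete Strichartz norm, and summed the truncation errors in the dual norm without differentiating the potential. We adopt this strategy. Their estimates go back to Ignat [16] and use a frequency filter and a uniform step, neither of which is available here. We therefore measure each iterate by the Strichartz norm of its free evolution over the next slice. The many-body norms are of the type used in [14, 23], and the retarded estimate follows from a dyadic argument in the manner of Christ and Kiselev [7].

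The second obstacle is that a slice depends nonlinearly on $V$. Its amplitude is a product of $M$ factors, each of which oscillates infinitely often near the segments that meet a collision plane. We show that the Coulomb action of a segment is the sum of a Schur multiplier (see [5]) and a square integrable kernel. The first part can be exponentiated in a Banach algebra. The second is controlled by a Hilbert–Schmidt bound in the colliding variables. Up to a small remainder, the slice is then a first-order term multiplied by a superposition of plane waves. By Galilean invariance, plane waves do not change Strichartz norms.

Section 2 defines the path integral and states the results. Section 3 collects the tools, Section 4 proves the error estimate, and Section 5 proves the lower bounds. Section 6 concludes.

We write $U(t)=e^{it\Delta}$. The symbol $\|\cdot\|$ denotes the norm of $L^2(\mathbb R^n)$ or the operator norm on that space, and $\langle\cdot,\cdot\rangle$ is linear in its first argument. The constants $C$, $c$, and those implied by $\lesssim$, depend only on $V$.

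## 2. The polygonal path integral and main results

### 2.1. The polygonal path integral

Let $\mathcal P:0=t_0<t_1<\dots<t_m=t$ be a partition, with steps $\tau_j=t_j-t_{j-1}$ and mesh $h=\max_j\tau_j$. Given $y_0,\dots,y_m\in\mathbb R^n$, let $\gamma$ be the piecewise affine path with $\gamma(t_j)=y_j$. Its action is

$$
S(\gamma)=\int_0^t\Big(\tfrac14|\dot\gamma(s)|^2-V(\gamma(s))\Big)\,ds .
$$

Fix $\chi\in C_c(\mathbb R^n)$ with $\chi(0)=1$. The polygonal path integral is

$$
(E_{\mathcal P}f)(y_m)=\lim_{\delta\to0}\ \prod_{j=1}^m(4\pi i\tau_j)^{-n/2}\int e^{iS(\gamma)}f(y_0)\prod_{j=0}^{m-1}\chi(\delta y_j)\,dy_j . \tag{2.1}
$$

For a function $W$ we denote its mean over a segment by

$$
\overline W(x,y)=\int_0^1W(sx+(1-s)y)\,ds .
$$

With $k_\tau(x)=(4\pi i\tau)^{-n/2}e^{i|x|^2/(4\tau)}$, one slice is the operator

$$
(E(\tau)f)(x)=\int_{\mathbb R^n}k_\tau(x-y)\,e^{-i\tau\overline V(x,y)}f(y)\,dy , \tag{2.2}
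$$

defined at first for compactly supported $f\in L^2$. Multiplication by $\chi(\delta\,\cdot)$ tends strongly to the identity. Hence, once the slices are known to be bounded on $L^2$, the limit (2.1) exists in $L^2$ and

$$
E_{\mathcal P}=E(\tau_m)\cdots E(\tau_1).
$$

### 2.2. Main results

Set $\varepsilon(\tau)=\tau^{1/2}|\log\tau|^3$. This function is increasing on $(0,e^{-6}]$.

**Theorem 2.1 (Norm convergence).** *Let $V$ be given by (1.2). There exist $\tau_0\in(0,e^{-6}]$ and $C>0$ such that $E(\tau)$ is bounded on $L^2$ for $0<\tau\le\tau_0$, and*

$$
\big\|E_{\mathcal P}-e^{-itH}\big\|\le\exp\big(C(1+t)\,\varepsilon(h)\big)-1
$$

*for every $t>0$ and every partition $\mathcal P$ of $[0,t]$ with mesh $h\le\tau_0$. In particular, the error is $O\big((1+t)h^{1/2}|\log h|^3\big)$ as long as $(1+t)\varepsilon(h)\le1$.*

No regularity of the initial datum is needed, and there is no condition on the ratios of the steps.

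**Theorem 2.2 (Optimality).** *Let $V$ be given by (1.2). There is $c>0$ such that the following hold for all sufficiently small $\tau$.*

*(a) For every $t\ge\tau$, some partition of $[0,t]$ with mesh $\tau$ satisfies $\|E_{\mathcal P}-e^{-itH}\|\ge c\tau^{1/2}$.*

*(b) For every $m\ge1$, $\ \max_{l\in\{m,m+1\}}\|E(\tau)^l-e^{-il\tau H}\|\ge c\tau^{1/2}$.*

*(c) If some $c_\alpha>0$, then $\|E(\tau)\|\ge1+c\tau^{1/2}$.*

For one nucleus, formula (3.5) below makes the slice explicit.

**Corollary 2.3 (Hydrogen atom).** *Let $N=1$ and $V=-Z/|x|$. Then*

$$
(E(\tau)f)(x)=\int_{\mathbb R^3}\frac{e^{i|x-y|^2/(4\tau)}}{(4\pi i\tau)^{3/2}}\left(\frac{|x|+|y|+|x-y|}{|x|+|y|-|x-y|}\right)^{iZ\tau/|x-y|}f(y)\,dy,
$$

*and $\|E(t/m)^m-e^{-itH}\|=O(m^{-1/2}\log^3m)$ for each $t>0$.*

## 3. Technical tools and estimates

### 3.1. Estimates for oscillatory integral operators

Fix $\tau>0$. For $a\in L^1_{\rm loc}(\mathbb R^n\times\mathbb R^n)$, let $T(a)$ be the operator with kernel $k_\tau(x-y)a(x,y)$. It is defined as a sesquilinear form on bounded functions with compact support. When this form is bounded on $L^2$, we identify it with the corresponding operator. Thus $T(1)=U(\tau)$.

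We use two algebras of multipliers. The algebra $\mathfrak S$ consists of the functions

$$
b(x,y)=\int p_\omega(x)\,q_\omega(y)\,d\mu(\omega),\qquad |p_\omega|\le1,\quad|q_\omega|\le1,
$$

where $p,q$ are jointly measurable and $\mu$ is a finite complex measure. The norm $\|b\|_{\mathfrak S}$ is the infimum of the total variation of $\mu$. The algebra $\mathfrak A$ is defined in the same way, with $p_\omega$ and $q_\omega$ required to be plane waves. Both norms are submultiplicative and countably subadditive, and

$$
\|b\|_{L^\infty}\le\|b\|_{\mathfrak S}\le\|b\|_{\mathfrak A}.
$$

Expanding in power series, we see that an entire function of finitely many elements of either algebra belongs to that algebra. Its norm is bounded in terms of the norms of those elements.

**Lemma 3.1.** *(i) For $b\in\mathfrak S$,*

$$
\|T(ab)\|\le\|b\|_{\mathfrak S}\,\|T(a)\| . \tag{3.1}
$$

*(ii) Let $x=(x',x'')\in\mathbb R^{n'}\times\mathbb R^{n-n'}$ be orthogonal coordinates, and let $T''$ be the analogue of $T$ in the variables $x''$ (multiplication by a scalar if $n'=n$). If $\|T''(a(x',\cdot\,,y',\cdot))\|\le\omega(x',y')$ almost everywhere, then*

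$$
\|T(a)\|\le(4\pi\tau)^{-n'/2}\,\|\omega\|_{L^2(\mathbb R^{2n'})} . \tag{3.2}
$$

*(iii) Let $W$ be the Fourier transform of a finite measure on $\mathbb R^n$, and let $0\le s\le1$. Put $\sigma=s(1-s)\tau$. Then*

$$
T\big(W(sx+(1-s)y)\big)=U((1-s)\tau)\,\big(e^{-i\sigma\Delta}W\big)\,U(s\tau), \tag{3.3}
$$

*where the middle factor acts by multiplication.*

*Proof.* By Fubini's theorem, $T(ab)=\int p_\omega T(a)q_\omega\,d\mu$. This gives (i).

For (ii), factor $k_\tau$ into the kernels in $x'$ and in $x''$. The first has modulus $(4\pi\tau)^{-n'/2}$, so

$$
|\langle T(a)f,g\rangle|\le(4\pi\tau)^{-n'/2}\iint\omega(x',y')\,\|f(y',\cdot)\|_{L^2}\|g(x',\cdot)\|_{L^2}\,dx'dy' .
$$

The Cauchy–Schwarz inequality gives (3.2).

For (iii) it suffices to take $W=e^{i\xi\cdot x}$. The left side is then $e^{is\xi\cdot x}U(\tau)e^{i(1-s)\xi\cdot x}$, and $e^{-i\sigma\Delta}W=e^{i\sigma|\xi|^2}W$. Both sides of (3.3) send the frequency $p$ to $p+\xi$. The phases agree because

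$$
|p+(1-s)\xi|^2=s|p|^2+(1-s)|p+\xi|^2-s(1-s)|\xi|^2 .\qquad\square
$$

Identity (3.3) is the real-time form of the familiar formula for the mean of a potential over a Brownian bridge.

### 3.2. Estimates for the Coulomb action

In this subsection $x,y\in\mathbb R^3$. The first lemma is a version of the classical $L^2$ bound for the X-ray transform.

**Lemma 3.2.** *For every ball $B\subset\mathbb R^3$ of radius $\rho$,*

$$
\|\overline W\|_{L^2(B\times B)}\lesssim\rho\,\|W\|_{L^{3/2}(B)} . \tag{3.4}
$$

*Proof.* Write the square of $\overline W$ as a double integral over $s,s'\in[0,1]$. Substitute $z=sx+(1-s)y$ and $z'=s'x+(1-s')y$. The Jacobian is $|s-s'|^3$. Moreover $z,z'\in B$ and $|z-z'|\le2\rho|s-s'|$. Integrating first in $s,s'$ gives

$$
\|\overline W\|^2_{L^2(B\times B)}\le4\rho^2\iint_{B\times B}\frac{|W(z)||W(z')|}{|z-z'|^2}\,dz\,dz' .
$$

The Hardy–Littlewood–Sobolev inequality finishes the proof. $\square$

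Let $v(x,y)=\int_0^1|sx+(1-s)y|^{-1}ds$. By (3.4), $\|v\|_{L^2(B_\rho\times B_\rho)}\lesssim\rho^2$, where $B_\rho=\{|x|<\rho\}$. Put

$$
\Sigma=|x|+|y|,\qquad w=1-\frac{|x-y|^2}{\Sigma^2}=\frac{|x||y|}{\Sigma^2}\,|\hat x+\hat y|^2\in[0,1],\qquad \hat x=\frac x{|x|}.
$$

The classical formula for the potential of a uniformly charged segment gives

$$
v=\frac1{|x-y|}\log\frac{\Sigma+|x-y|}{\Sigma-|x-y|}=\frac2\Sigma\int_0^1\frac{d\theta}{1-\theta^2(1-w)}=\frac1\Sigma\int_0^\infty\frac{du}{(u+w)\sqrt{1+u}} . \tag{3.5}
$$

The last step is the substitution $\theta=(1+u)^{-1/2}$.

**Lemma 3.3.** *Let $\Omega_j=\{2^j\le\max(|x|,|y|)<2^{j+1}\}$. There is a decomposition into real functions*

$$
v=\sum_{j\ge0}v_j+v_*,\qquad 0\le v_j\le\mathbf 1_{\Omega_j}v,\qquad\|v_j\|_{\mathfrak S}\lesssim2^{-j}(1+j)^2,\qquad v_*\in L^2(\mathbb R^6).
$$

*Proof.* For an integer $l\ge1$ define

$$
v^{(l)}=\mathbf 1_{\Omega_0}\,\mathbf 1_{\{\min(|x|,|y|)\ge2^{-l}\}}\ \frac1\Sigma\int_{2^{-4l}}^\infty\frac{du}{(u+w)\sqrt{1+u}} .
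$$

We claim that

$$
\|v^{(l)}\|_{\mathfrak S}\lesssim l^2,\qquad\|\mathbf 1_{\Omega_0}v-v^{(l)}\|_{L^2}\lesssim2^{-l}. \tag{3.6}
$$

The set cut out by the two indicator functions is a disjoint union of $2l+1$ products of annuli. Up to exchanging $x$ and $y$, each has the form

$$
D=\{1\le|x|<2\}\times\{2^{-i}\le|y|<2^{1-i}\},\qquad0\le i\le l .
$$

For $\nu>0$ put $b=\nu|x||y|/\Sigma^2$ and $b_0=\nu2^{-i}$. On $D$ we have $b_0/16\le b\le4b_0$. Writing the Gaussian $e^{-b|\hat x+\hat y|^2}$ as a Fourier integral,

$$
\frac{e^{-\nu w}}{\Sigma}=\int_{\mathbb R^3}e^{i\xi\cdot\hat x}\,e^{i\xi\cdot\hat y}\,F_\xi(|x|,|y|)\,d\xi,\qquad F_\xi=\frac{e^{-|\xi|^2/(4b)}}{\Sigma\,(4\pi b)^{3/2}} .
$$

Let $r=|x|$. On $D$ we have $|\partial_rb|\lesssim b$, and therefore

$$
|F_\xi|+|\partial_rF_\xi|\lesssim b_0^{-3/2}e^{-|\xi|^2/(32b_0)} .
$$

The integral of the right side in $\xi$ is independent of $b_0$. We separate the remaining variables by

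$$
F_\xi(|x|,|y|)=F_\xi(1,|y|)+\int_1^2\mathbf 1_{\{|x|>r\}}\,\partial_rF_\xi(r,|y|)\,dr .
$$

This shows that $\|\mathbf 1_D\Sigma^{-1}e^{-\nu w}\|_{\mathfrak S}\lesssim1$, uniformly in $\nu$ and $i$. Integrating these representations against $e^{-\nu u}d\nu$ gives $\|\mathbf 1_D\Sigma^{-1}(u+w)^{-1}\|_{\mathfrak S}\lesssim1/u$. The integral in $u$ and the sum over $D$ each contribute a factor $O(l)$. This proves the first bound in (3.6).

For the second bound, note that

$$
\int_0^\delta\frac{du}{u+w}=\log(1+\delta/w)\le4(\delta/w)^{1/4}.
$$

On $\Omega_0$ it follows that $v\lesssim w^{-1/4}$, and that the range $u<2^{-4l}$ contributes $O(2^{-l}w^{-1/4})$ to (3.5). Also on $\Omega_0$,

$$
w^{-1/2}\le4(|x||y|)^{-1/2}|\hat x+\hat y|^{-1}.
$$

The right side is integrable on $\Omega_0$. Its integral over the part where $\min(|x|,|y|)<2^{-l}$ is $O(2^{-5l/2})$. This proves (3.6).

Now set $v_j(x,y)=2^{-j}v^{(3j+1)}(2^{-j}x,2^{-j}y)$. Dilations preserve the norm of $\mathfrak S$, which gives the bound on $\|v_j\|_{\mathfrak S}$. Since $v$ is homogeneous of degree $-1$,

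$$
\|\mathbf 1_{\Omega_j}v-v_j\|_{L^2}\lesssim2^{-j}\,2^{3j}\,2^{-3j}=2^{-j}.
$$

These bounds are summable and $v\in L^2(B_1\times B_1)$, so $v_*\in L^2(\mathbb R^6)$. $\square$

### 3.3. Discrete Strichartz estimates

For each $\alpha$, complete $z=x^\alpha$ to Euclidean coordinates $(z,z')$ on $\mathbb R^n$, and let $\|f\|_{\alpha,r}=\|f\|_{L^r_zL^2_{z'}}$. For $r\in\{4,6\}$ and an interval $I$, define

$$
\|f\|_{X_r}=\|f\|+\sum_\alpha\|f\|_{\alpha,r},\qquad|f|_{r,I}=\Big(\int_I\|U(t)f\|_{X_r}^2\,dt\Big)^{1/2}.
$$

The norm of $X_r$ depends only on $|f|$ and is translation invariant. Hölder's inequality gives

$$
|\langle W(x^\alpha)f,g\rangle|\le\min\Big\{\|W\|_{L^\infty}\|f\|\|g\|,\ \|W\|_{L^2}\|f\|_{X_4}\|g\|_{X_4},\ \|W\|_{L^{3/2}}\|f\|_{X_6}\|g\|_{X_6}\Big\}. \tag{3.7}
$$

We use the endpoint estimate of Keel and Tao [18]:

$$
\|e^{it\Delta}f\|_{L^2(\mathbb R;L^6(\mathbb R^3))}\lesssim\|f\|_{L^2(\mathbb R^3)}.
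$$

Since $e^{it\Delta_{z'}}$ is unitary on $L^2_{z'}$, Minkowski's inequality extends it to the norms $\|\cdot\|_{\alpha,6}$. Moreover $\|f\|_{\alpha,4}\le\|f\|^{1/4}\|f\|_{\alpha,6}^{3/4}$. Hence, for $|I|\le3$,

$$
|I|^{1/2}\|f\|\le|f|_{r,I}\lesssim|I|^{\kappa_r}\|f\|,\qquad|f|_{4,I}\lesssim|f|_{6,I},\qquad\kappa_4=\tfrac18,\quad\kappa_6=0 . \tag{3.8}
$$

**Lemma 3.4.** *Let $I_1,\dots,I_m$ be consecutive intervals whose union $I$ has length at most $1$. Let $r,\tilde r\in\{4,6\}$, not both equal to $6$. Suppose that $d_k\in L^2$ satisfy $|\langle d_k,g\rangle|\le\theta_k|g|_{\tilde r,I_k}$ for all $g\in L^2$. Then the sums $s_j=\sum_{k\le j}d_k$ satisfy*

$$
\max_j\|s_j\|\lesssim\|\theta\|_{\ell^2},\qquad\Big(\sum_{j=1}^m|s_{j-1}|^2_{r,I_j}\Big)^{1/2}\lesssim|I|^{\kappa_r+\kappa_{\tilde r}}\|\theta\|_{\ell^2}.
$$

*Proof.* The first bound follows from $|\langle s_j,g\rangle|\le\|\theta\|_{\ell^2}|g|_{\tilde r,I}$ and (3.8).

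Let $\mu_k$ be the midpoint of $I_k$. Consider the half-open dyadic subintervals $Q$ of $I$ whose left half $Q^-$ and right half $Q^+$ each contain one of these midpoints. Put $d_Q=\sum_{\mu_k\in Q^-}d_k$. For $k<j$ there is exactly one such $Q$ with $\mu_k\in Q^-$ and $\mu_j\in Q^+$. Therefore

$$
s_{j-1}=\sum_{Q:\ \mu_j\in Q^+}d_Q .
$$

If $\mu_k\in Q$, then $Q$ contains another midpoint, which lies outside $I_k$. Thus $|I_k|\le2|Q|$, and $I_k$ lies in the concentric triple $3Q$. Applying (3.8) twice on $3Q$ gives

$$
\sum_{\mu_j\in Q^+}|d_Q|^2_{r,I_j}\lesssim|Q|^{2\kappa_r}\|d_Q\|^2\lesssim|Q|^{2\kappa_r+2\kappa_{\tilde r}}\sum_{\mu_k\in Q}\theta_k^2 .
$$

The intervals $Q$ of length $2^{-l}|I|$ are disjoint. Together they contribute at most $C(2^{-l}|I|)^{\kappa_r+\kappa_{\tilde r}}\|\theta\|_{\ell^2}$ to the norm in question. The sum over $l\ge0$ converges because $\kappa_r+\kappa_{\tilde r}>0$. $\square$

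The continuous version follows. Let $\tau\le1$, and let $F\in C([0,\tau];L^2)$ satisfy $|\langle F(t),g\rangle|\le\theta(t)\|g\|_{X_4}$. Apply the lemma to $d_k=\int_{I_k}U(-t)F(t)\,dt$ and let the mesh tend to zero. The norm of $X_4$ is lower semicontinuous on $L^2$, so Fatou's lemma gives

$$
\Big\|\int_0^tU(t-t')F(t')\,dt'\Big\|_{L^2([0,\tau];X_4)}\lesssim\tau^{1/4}\|\theta\|_{L^2(0,\tau)} . \tag{3.9}
$$

## 4. Error estimate

Throughout this section $0<\tau\le\tau_0$ with $\tau_0$ small, and

$$
K=\tau^{-1/2},\qquad L=|\log\tau|,\qquad\Phi=\tau\overline V .
$$

Thus $E(\tau)=T(e^{-i\Phi})$.

We measure one-step operators against the norms of Section 3.3. For a bounded operator $B$ and $r\in\{4,6\}$, let $[B]_r$ be the least constant such that

$$
|\langle Bf,U(\tau)g\rangle|\le[B]_r\,|f|_{r,[0,\tau]}\,|g|_{r,[0,\tau]}\qquad\text{for all }f,g\in L^2 .
$$

**Lemma 4.1.** *We have $[B]_r\le\tau^{-1}\|B\|$ and $[B]_6\lesssim[B]_4$. If $T(a)$ is bounded and $b\in\mathfrak A$, then*

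$$
[T(ab)]_r\le\|b\|_{\mathfrak A}\,[T(a)]_r . \tag{4.1}
$$

*Proof.* The first two bounds follow from (3.8). For (4.1) it suffices to take $b=e^{i(\xi\cdot x+\eta\cdot y)}$. Then $\langle T(ab)f,U(\tau)g\rangle=\langle T(a)\tilde f,U(\tau)\tilde g\rangle$, where

$$
\tilde f=e^{i\eta\cdot x}f,\qquad\tilde g=U(-\tau)e^{-i\xi\cdot x}U(\tau)g .
$$

By Galilean invariance, $|U(t)\tilde f|$ and $|U(t)\tilde g|$ are translates of $|U(t)f|$ and $|U(t)g|$. Their norms in $X_r$ are therefore unchanged. $\square$

We decompose the Coulomb potential into Gaussians:

$$
\frac1{|z|}=\int_0^\infty G_\lambda(z)\,d\lambda,\qquad G_\lambda(z)=\frac2{\sqrt\pi}\,e^{-\lambda^2|z|^2},\qquad z\in\mathbb R^3.
$$

For $\operatorname{Re}\zeta\ge0$,

$$
e^{\zeta\Delta}G_\lambda(z)=\frac2{\sqrt\pi}\,(1+4\zeta\lambda^2)^{-3/2}\exp\Big(-\frac{\lambda^2|z|^2}{1+4\zeta\lambda^2}\Big). \tag{4.2}
$$

Hence, for $\sigma\ge0$, the function $G_{\lambda,\sigma}=e^{-i\sigma\Delta}G_\lambda$ satisfies

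$$
\|G_{\lambda,\sigma}\|_{L^\infty}\lesssim(1+\sigma\lambda^2)^{-3/2},\qquad\|G_{\lambda,\sigma}\|_{L^2}\lesssim\lambda^{-3/2},\qquad\|G_{\lambda,\sigma}\|_{L^{3/2}}\lesssim\lambda^{-2}(1+\sigma\lambda^2)^{1/2}. \tag{4.3}
$$

For an interval $J\subset(0,\infty)$ set

$$
Y_J=\int_JG_\lambda\,d\lambda,\qquad V_J=\sum_\alpha c_\alpha Y_J(x^\alpha),\qquad\Phi_J=\tau\overline{V_J},\qquad A_J=\int_0^\tau U(\tau-t)V_JU(t)\,dt .
$$

The last integral is understood as a form. It defines a bounded operator by (3.7) and (3.8), since $Y_J\in L^2+L^\infty$. The subscripts $\le\Lambda$ and $>\Lambda$ stand for $J=(0,\Lambda]$ and $J=(\Lambda,\infty)$, and $A=A_{(0,\infty)}$.

We begin with the term of first order in the potential.

**Proposition 4.2.** *Uniformly in $J$ and $\Lambda>0$,*

$$
\|\Phi_{\le\Lambda}\|_{\mathfrak A}\lesssim\tau\Lambda,\qquad\|T(\Phi_{>\Lambda})\|\lesssim\Lambda^{-1},\qquad\|T(\Phi_J)\|\lesssim\tau^{1/2}, \tag{4.4}
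$$

$$
[T(\Phi_J)]_4+[A_J]_4\lesssim1,\qquad[T(\Phi_{>K})]_6+[T(\Phi)-A]_6\lesssim\tau^{1/2}L . \tag{4.5}
$$

*The same bounds hold for the contribution of each single index $\alpha$.*

*Proof.* Each $G_\lambda$ is the Fourier transform of a positive measure of mass $2/\sqrt\pi$. This gives the first bound in (4.4).

By (3.3), with $\sigma(t)=t(\tau-t)/\tau$,

$$
T(\Phi_J)=\sum_\alpha c_\alpha\int_J\int_0^\tau U(\tau-t)\,G_{\lambda,\sigma(t)}(x^\alpha)\,U(t)\,dt\,d\lambda . \tag{4.6}
$$

The integral in $\lambda$ may be taken outside the form because $v$ is locally integrable. The operator $A_J$ is given by the same formula with $\sigma=0$. The remaining bounds in (4.4) follow from

$$
\int_0^\tau(1+\sigma(t)\lambda^2)^{-3/2}\,dt\lesssim\min(\tau,\lambda^{-2}). \tag{4.7}
$$

For (4.5) we insert (3.7) and (4.3) into (4.6). Using $L^\infty$ for $\lambda\le1$ and $L^2$ for $\lambda>1$ gives the first bound. Using $L^{3/2}$ for $K<\lambda\le K^2$ and $L^2$ for $\lambda>K^2$ gives

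$$
[T(\Phi_{>K})]_6+[A_{>K}]_6\lesssim\int_K^{K^2}\frac{\tau^{1/2}}{\lambda}\,d\lambda+\int_{K^2}^\infty\lambda^{-3/2}\,d\lambda\lesssim\tau^{1/2}L .
$$

If $\lambda\le K$ and $0\le\sigma\le\tau$, then $\sigma\lambda^2\le1$, and scaling shows that

$$
\|G_{\lambda,\sigma}-G_\lambda\|_{L^{3/2}}=\lambda^{-2}\big\|(e^{-i\sigma\lambda^2\Delta}-1)G_1\big\|_{L^{3/2}}\lesssim\tau .
$$

Thus $[T(\Phi_{\le K})-A_{\le K}]_6\lesssim\tau K=\tau^{1/2}$, which completes (4.5). $\square$

Next we treat the nonlinear dependence on the potential. Let

$$
\Psi=\Phi_{\le1/\tau},\qquad\varphi(z)=\frac{e^{-iz}-1}{z}=-i+z\,\tilde\varphi(z).
$$

The functions $\varphi$ and $\tilde\varphi$ are entire, and $\|\Psi\|_{\mathfrak A}\lesssim1$ by (4.4).

**Proposition 4.3.** *The operator $E(\tau)$ is bounded on $L^2$, and*

$$
E(\tau)=U(\tau)+T\big(\Phi\,\varphi(\Psi)\big)+\mathcal R,\qquad\|\mathcal R\|\lesssim\tau^{3/2}L^3 . \tag{4.8}
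$$

*Proof.* The second term on the right is bounded by (3.1) and (4.4). So it suffices to estimate $\mathcal R$.

Since $\tau v(x,y)=v(x/\tau,y/\tau)$, Lemma 3.3 gives $\Phi=\Theta+\Xi$, where

$$
\Theta=\sum_\beta c_\beta\sum_{j\ge0}v_j\Big(\frac{x^\beta}\tau,\frac{y^\beta}\tau\Big),\qquad\Xi=\sum_\alpha\Xi_\alpha,\qquad\Xi_\alpha=c_\alpha v_*\Big(\frac{x^\alpha}\tau,\frac{y^\alpha}\tau\Big).
$$

We have $\|\Theta\|_{\mathfrak S}\lesssim1$. Let $Q=(\varphi(\Theta)-\varphi(\Psi))/(\Theta-\Psi)$, which is an entire function of $(\Theta,\Psi)$. Then

$$
e^{-i\Theta}-1-\Theta\varphi(\Psi)=\Theta(\Theta-\Psi)Q,\qquad\Theta-\Psi=\Phi_{>1/\tau}-\Xi .
$$

The amplitude of $\mathcal R$ is therefore

$$
e^{-i\Phi}-1-\Phi\varphi(\Psi)=e^{-i\Theta}(e^{-i\Xi}-1)-\big(\varphi(\Psi)+\Theta Q\big)\,\Xi+Q\,\Theta\,\Phi_{>1/\tau}.
$$

The factors $e^{-i\Theta}$, $\varphi(\Psi)+\Theta Q$ and $Q$ are bounded in $\mathfrak S$. By (3.1) it remains to prove

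$$
\|T(\Xi)\|+\|T(e^{-i\Xi}-1)\|\lesssim\tau^{3/2}, \tag{4.9}
$$

$$
\|T(\Theta\,\Phi_{>1/\tau})\|\lesssim\tau^{3/2}L^3 . \tag{4.10}
$$

*Proof of (4.9).* As a function of $(x^\alpha,y^\alpha)$, $\Xi_\alpha$ has norm $O(\tau^3)$ in $L^2(\mathbb R^6)$. So (3.2) with $n'=3$ gives $\|T(\Xi_\alpha)\|\lesssim\tau^{3/2}$.

Put $\omega_\alpha=e^{-i\Xi_\alpha}-1$. Since $\Xi_\alpha$ is real, $|\omega_\alpha|\le\min(2,|\Xi_\alpha|)$. The function $e^{-i\Xi}-1$ is the sum of the products $\prod_{\alpha\in\mathcal B}\omega_\alpha$ over the nonempty sets $\mathcal B\subset\{1,\dots,M\}$.

Fix $\mathcal B$, and choose among the vectors $e_\alpha$, $\alpha\in\mathcal B$, a basis $e_{\alpha_1},\dots,e_{\alpha_l}$ of their span $\mathcal S$. Let $x'$ be the component of $x$ in $\mathcal S\otimes\mathbb R^3$. The product depends only on $(x',y')$, and $x'\mapsto(x^{\alpha_1},\dots,x^{\alpha_l})$ is an affine isomorphism. We bound the $l$ basis factors by $|\Xi_{\alpha_i}|$ and the others by $2$. Then (3.2) with $n'=3l$ gives the bound $C\tau^{-3l/2}\tau^{3l}\lesssim\tau^{3/2}$.

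*Proof of (4.10).* Fix $\alpha,\beta$ and put

$$
W=Y_{>1/\tau},\qquad\phi=\tau\overline W(x^\alpha,y^\alpha),\qquad\vartheta_j=v_j(x^\beta/\tau,y^\beta/\tau),\qquad\rho_j=2^{j+1}\tau .
$$

We have $\|W\|_{L^{3/2}}\lesssim\tau$ by (4.3), and $\|T(\phi)\|\lesssim\tau$ by (4.4). The function $\vartheta_j$ vanishes unless $x^\beta,y^\beta\in B_{\rho_j}$. We bound $\sum_j\|T(\vartheta_j\phi)\|$ in three cases.

*Case 1: $2^j>K$.* By (3.1), $\|T(\vartheta_j\phi)\|\lesssim2^{-j}(1+j)^2\tau$. These terms sum to $O(\tau^{3/2}L^2)$.

*Case 2: $2^j\le K$ and $e_\alpha=\pm e_\beta$.* Then $x^\alpha\mp x^\beta$ is constant, so $\vartheta_j\phi$ depends only on $(x^\beta,y^\beta)$. By (3.2), (3.4) and the bound $|\vartheta_j|\le\|v_j\|_{\mathfrak S}$,

$$
\|T(\vartheta_j\phi)\|\lesssim\tau^{-3/2}\cdot2^{-j}(1+j)^2\cdot\tau\rho_j\|W\|_{L^{3/2}}\lesssim\tau^{3/2}(1+j)^2 .
$$

These terms sum to $O(\tau^{3/2}L^3)$.

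*Case 3: $2^j\le K$ and $e_\alpha\ne\pm e_\beta$.* We apply (3.2) with $x'$ the component of $x$ in $e_\beta\otimes\mathbb R^3$. Let $\varkappa>0$ be the length of the component of $e_\alpha$ orthogonal to $e_\beta$. For fixed $x',y'$,

$$
sx^\alpha+(1-s)y^\alpha=\varkappa\big(s\tilde x+(1-s)\tilde y\big)+z_s ,
$$

where $\tilde x\in\mathbb R^3$ consists of three orthonormal coordinates of $x''$, and $z_s$ does not depend on $(x'',y'')$. Apply (3.3) in the variables $x''$, for each $s$ and each Gaussian in $W$. The multiplier that appears has supremum $\|G_{\lambda,\varkappa^2\sigma}\|_{L^\infty}$. Hence (4.7) gives

$$
\|T''(\phi)\|\lesssim\int_{1/\tau}^\infty(\varkappa\lambda)^{-2}\,d\lambda\lesssim\tau ,
$$

uniformly in $x',y'$. Moreover $\|\vartheta_j\|_{L^2(\mathbb R^6)}\le\tau\|v\|_{L^2(B_{\rho_j}\times B_{\rho_j})}\lesssim\tau\rho_j^2$. Thus

$$
\|T(\vartheta_j\phi)\|\lesssim\tau^{-3/2}\cdot\tau\rho_j^2\cdot\tau=\tau^{1/2}\rho_j^2 .
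$$

Since $\rho_j\le2\tau^{1/2}$, these terms sum to $O(\tau^{3/2})$. This proves (4.10). $\square$

The exact propagator has a matching expansion.

**Proposition 4.4.** *We have $[\,e^{-i\tau H}-U(\tau)+iA\,]_4\lesssim\tau^{1/2}$.*

*Proof.* By density we may take $f\in H^2$. Let $u(t)=e^{-itH}f$. The Sobolev and Hardy inequalities show that $u$ is continuous in $X_4$ and that each $V_Ju$ is continuous in $L^2$. Duhamel's formula reads

$$
u_1(t):=u(t)-U(t)f=-i\int_0^tU(t-t')\,(V_{>K}+V_{\le K})\,u(t')\,dt' .
$$

Integrating the norms of the Gaussians gives

$$
\|Y_{>K}\|_{L^2}\lesssim K^{-1/2}=\tau^{1/4},\qquad\|Y_{\le K}\|_{L^4}\lesssim K^{1/4}=\tau^{-1/8}.
$$

For the part with $V_{>K}$ we use (3.7) and (3.9). For the part with $V_{\le K}$ we use Minkowski's inequality, (3.8), and $\|V_{\le K}u\|\lesssim\tau^{-1/8}\|u\|_{X_4}$. With time norms taken on $[0,\tau]$, this gives

$$
\|u_1\|_{L^2X_4}\lesssim\tau^{1/4}\tau^{1/4}\|u\|_{L^2X_4}+\tau^{1/8}\|V_{\le K}u\|_{L^1L^2}\lesssim\tau^{1/2}\|u\|_{L^2X_4}.
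$$

Since $u=U(\cdot)f+u_1$ and $\tau$ is small, $\|u_1\|_{L^2X_4}\lesssim\tau^{1/2}|f|_{4,[0,\tau]}$. Finally,

$$
\big\langle(e^{-i\tau H}-U(\tau)+iA)f,\,U(\tau)g\big\rangle=-i\int_0^\tau\langle Vu_1(t),U(t)g\rangle\,dt .
$$

The claim follows from (3.7), because $|z|^{-1}\in L^2+L^\infty$. $\square$

We now combine these results. The first bound below gives stability, and the second gives consistency.

**Proposition 4.5.** *We have*

$$
[E(\tau)-U(\tau)]_4+[e^{-i\tau H}-U(\tau)]_4\lesssim1,\qquad[E(\tau)-e^{-i\tau H}]_6\lesssim\varepsilon(\tau).
$$

*Proof.* By Lemma 4.1 and (4.8), $[\mathcal R]_r\lesssim\varepsilon(\tau)\lesssim1$. The first bound then follows from (4.1), (4.5) and Proposition 4.4.

For any $\Lambda>0$ we can rewrite (4.8) as

$$
E(\tau)-U(\tau)+iT(\Phi)=T\big(\Phi_{>\Lambda}\cdot\Psi\tilde\varphi(\Psi)\big)+T\big(\Psi\cdot\Phi_{\le\Lambda}\tilde\varphi(\Psi)\big)+\mathcal R . \tag{4.11}
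$$

Take $\Lambda=K$. By (4.1), (4.4) and (4.5), the value of $[\,\cdot\,]_6$ on the right side is at most

$$
C[T(\Phi_{>K})]_6+C[T(\Psi)]_4\,\|\Phi_{\le K}\|_{\mathfrak A}+C\varepsilon(\tau)\lesssim\varepsilon(\tau).
$$

By (4.5) we may replace $T(\Phi)$ by $A$ on the left. Proposition 4.4 then gives the second bound. $\square$

*Proof of Theorem 2.1.* Boundedness of $E(\tau)$ is part of Proposition 4.3. We first assume $t\le T_*$, where $T_*\le1$ is a small constant depending only on $V$. Let $I_j=[t_{j-1},t_j]$. For a sequence $a=(a_j)_{j=0}^m$ in $L^2$ put

$$
\|a\|_{(r)}=\Big(\sum_{j=1}^m|a_{j-1}|^2_{r,I_j}\Big)^{1/2}.
$$

This is finite by (3.8). If $[B]_r$ is defined with the step $\tau_j$, then a shift in time gives

$$
|\langle U(-t_j)\,B\,U(t_{j-1})f,\,g\rangle|\le[B]_r\,|f|_{r,I_j}\,|g|_{r,I_j}. \tag{4.12}
$$

*Step 1: stability.* Fix $f\in L^2$. Let $a_0=f$ and $a_j=U(-t_j)E(\tau_j)\cdots E(\tau_1)f$. Then

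$$
a_j-a_{j-1}=U(-t_j)\big(E(\tau_j)-U(\tau_j)\big)U(t_{j-1})\,a_{j-1}.
$$

By (4.12) and Proposition 4.5, Lemma 3.4 applies with $\tilde r=4$ and $\theta_j=C|a_{j-1}|_{4,I_j}$. Taking $r=4$ and then $r=6$, we find

$$
\|a\|_{(4)}\le C\|f\|+CT_*^{1/4}\|a\|_{(4)},\qquad\|a\|_{(6)}\le C\|f\|+C\|a\|_{(4)}.
$$

For $T_*$ small it follows that $\|a\|_{(6)}\lesssim\|f\|$.

*Step 2: the error for $t\le T_*$.* Let $\eta_j=a_j-U(-t_j)e^{-it_jH}f$. Then $\eta_0=0$ and

$$
\begin{aligned}
\eta_j-\eta_{j-1}={}&U(-t_j)\big(e^{-i\tau_jH}-U(\tau_j)\big)U(t_{j-1})\,\eta_{j-1}\\
&+U(-t_j)\big(E(\tau_j)-e^{-i\tau_jH}\big)U(t_{j-1})\,a_{j-1}.
\end{aligned}
$$

We apply Lemma 3.4 with $r=4$ to each of the two terms. For the first we take $\tilde r=4$ and $\theta_j=C|\eta_{j-1}|_{4,I_j}$. For the second we take $\tilde r=6$ and $\theta_j=C\varepsilon(h)|a_{j-1}|_{6,I_j}$. This gives

$$
\|\eta\|_{(4)}\le CT_*^{1/4}\|\eta\|_{(4)}+C\varepsilon(h)\|a\|_{(6)},\qquad\|\eta_m\|\le C\|\eta\|_{(4)}+C\varepsilon(h)\|a\|_{(6)}.
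$$

After decreasing $T_*$ if necessary, Step 1 yields

$$
\|E_{\mathcal P}-e^{-itH}\|\le C\varepsilon(h)\qquad\text{for }t\le T_* . \tag{4.13}
$$

*Step 3: arbitrary $t$.* Take $\tau_0\le T_*/2$. Group consecutive steps into blocks of length at most $T_*$, all but the last of length at least $T_*/2$. The number of blocks is $k\le1+2t/T_*$. By (4.13), the operator of each block is within $C\varepsilon(h)$ of the corresponding exact propagator, which is unitary. Expanding the product gives

$$
\|E_{\mathcal P}-e^{-itH}\|\le(1+C\varepsilon(h))^k-1 ,
$$

and the theorem follows. $\square$

**Remark 4.6 (Additional bounded potentials).** Let $V_0(x)=\int e^{i\xi\cdot x}d\mu(\xi)$ be real, with $\mu$ a finite measure. Theorem 2.1 holds for $V+V_0$, with constants depending also on $\mu$, if $\varepsilon(h)$ is replaced by $\varepsilon(h)+\varepsilon_0(h)$, where

$$
\varepsilon_0(h)=\int\min(2,h|\xi|^2)\,d|\mu|(\xi)\longrightarrow0\qquad(h\to0).
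$$

Indeed, $\Phi_0=\tau\overline{V_0}$ has norm $O(\tau)$ in $\mathfrak A$, and

$$
e^{-i\Phi-i\Phi_0}=e^{-i\Phi}-i\Phi_0+(e^{-i\Phi_0}-1+i\Phi_0)+(e^{-i\Phi}-1)(e^{-i\Phi_0}-1).
$$

By Lemma 4.1 and Proposition 4.5, the last two terms contribute $O(\tau)$ to $[\,\cdot\,]_4$. By (3.3), $T(\Phi_0)$ differs from $\int_0^\tau U(\tau-t)V_0U(t)\,dt$ by at most $\tau\varepsilon_0(\tau)$ in norm. In Proposition 4.4 one adds $V_0$ to $V_{\le K}$. The rest of the proof is unchanged. This covers Yukawa interactions, for which $\varepsilon_0(h)=O(h^{1/2})$.

## 5. Optimality of the error estimate

The lower bounds come from the failure of one slice to conserve mass.

*Proof of Theorem 2.2.* Take $\Lambda=\tau^{-3/4}$ in (4.11). By (3.1) and (4.4),

$$
\|E(\tau)-U(\tau)+iT(\Phi)\|\lesssim\Lambda^{-1}+\tau^{1/2}\cdot\tau\Lambda+\tau^{3/2}L^3\lesssim\tau^{3/4}.
$$

Since $\|T(\Phi)\|\lesssim\tau^{1/2}$, every unit vector $f$ satisfies

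$$
\|E(\tau)f\|^2=1+2\operatorname{Im}\langle T(\Phi)f,U(\tau)f\rangle+O(\tau^{3/4}). \tag{5.1}
$$

Fix $\alpha$. As the collision planes are distinct, there is a point $x_*$ with $x_*^\alpha=0$ and $x_*^\beta\ne0$ for $\beta\ne\alpha$. Let $f$ be the unit vector proportional to $e^{-|x-x_*|^2/(4\tau)}$. Under the probability density $|U(s\tau)f|^2$, the law of $x^\beta$ is the heat kernel at time $\tau(1+s^2)/2$, centered at $x_*^\beta$. Hence (4.6) gives

$$
\langle T(\Phi)f,U(\tau)f\rangle=\tau\sum_\beta c_\beta\int_0^1\int_0^\infty(e^{\zeta\Delta}G_\lambda)(x_*^\beta)\,d\lambda\,ds,\qquad\zeta=\tau\Big(\frac{1+s^2}2-is(1-s)\Big).
$$

By (4.2) and the substitution $u=\lambda(1+4\zeta\lambda^2)^{-1/2}$, the inner integral equals

$$
\frac2{\sqrt\pi}\int_0^{1/(2\sqrt\zeta)}e^{-u^2|x_*^\beta|^2}\,du .
$$

The integrand is entire, so we may integrate along a segment. On it $\operatorname{Re}u^2\ge|u|^2/2$. For $\beta\ne\alpha$ the integral is therefore $O(1)$. For $\beta=\alpha$ it equals $(\pi\zeta)^{-1/2}$, whose imaginary part is positive for $0<s<1$. So there is an absolute constant $C_*>0$ such that (5.1) becomes

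$$
\|E(\tau)f\|^2=1+C_*c_\alpha\,\tau^{1/2}+O(\tau^{3/4}).
$$

This proves (c). Since $e^{-i\tau H}$ is unitary, it also gives, for either sign of $c_\alpha$,

$$
\|E(\tau)-e^{-i\tau H}\|\gtrsim\tau^{1/2}. \tag{5.2}
$$

For (a), take a first step of length $\tau$ and refine the partition of $[\tau,t]$. By Theorem 2.1, $E_{\mathcal P}$ tends in norm to $e^{-i(t-\tau)H}E(\tau)$. Now (5.2) gives (a).

For (b), we use

$$
E(\tau)^{m+1}-e^{-i(m+1)\tau H}=\big(E(\tau)^m-e^{-im\tau H}\big)E(\tau)+e^{-im\tau H}\big(E(\tau)-e^{-i\tau H}\big),
$$

together with (5.2) and $\|E(\tau)\|\le2$. $\square$

Finally, we show that norm convergence is lost when the action is replaced by its one-point quadrature.

**Proposition 5.1.** *For every partition of $[0,t]$,*

$$
\big\|U(\tau_m)e^{-i\tau_mV}\cdots U(\tau_1)e^{-i\tau_1V}-e^{-itH}\big\|=2 .
$$

*Proof.* Both operators are unitary, so the distance is at most $2$. The potential is continuous and unbounded on the complement of the collision planes, which is connected. Hence there is a point $x_*$ in that set with $e^{-i\tau_1V(x_*)}=-1$.

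Let $f_k$ be the unit vector proportional to $e^{-k^2|x-x_*|^2}$. Then $e^{-i\tau_1V}f_k+f_k\to0$ as $k\to\infty$. The density $|U(s)f_k|^2$ is a Gaussian of width comparable to $k^{-1}+ks$, so

$$
\|VU(s)f_k\|\lesssim(k^{-1}+ks)^{-1}.
$$

Thus each later factor $e^{-i\tau_jV}$ changes the vector by $o(1)$, and the product maps $f_k$ to $-U(t)f_k+o(1)$. On the other hand,

$$
\|e^{-itH}f_k-U(t)f_k\|\le\int_0^t\|VU(s)f_k\|\,ds\lesssim k^{-1}\log(1+k^2t)\to0 .\qquad\square
$$

## 6. Conclusion

Feynman's polygonal path integral, with the exact action and the unregularized Coulomb potential, converges to the propagator of every atom and molecule. The convergence holds in operator norm and for arbitrary partitions, and its order is $\frac12$ up to a logarithmic factor. Single slices can amplify the norm by $1+c\tau^{1/2}$, but the discrete Strichartz estimates show that these amplifications do not compound.

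We have not shown that the logarithm is necessary, and we have not tracked the dependence of the constants on the number of particles. Pointwise convergence of the integral kernels, and time slicing along Coulomb trajectories, are not covered by our argument.
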